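\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\Cdb}{\mathbb{C}}
\newcommand{\Edb}{\mathbb{E}}
\newcommand{\Zdb}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HI}{H^\infty}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\bignorm}[1]{\bigl\Vert#1\bigr\Vert}
\newcommand{\Bignorm}[1]{\Bigl\Vert#1\Bigr\Vert}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{Maximal theorems and square functions on $L^p$-spaces without positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T\colon L^p(\Omega)\to L^p(\Omega)$ be an arbitrary linear contraction, with $1<p<\infty$ and $p\neq 2$. We prove that $T$ satisfies the maximal and pointwise ergodic theorems. If $T$ is analytic and $p>2$, we obtain
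$\norm{\sup_{n\geq 0}(n+1)^m|T^n(T-I)^mx|}_p\lesssim\norm{x}_p$ for all $m\geq 0$. Le Merdy and Xu had proved this for positive (or contractively regular) $T$, and the range $p>2$ is optimal. We also show that the negative generator of any contraction semigroup on $L^p(\Omega)$ has a bounded $\HI$ functional calculus. Consequently an analytic contraction and its adjoint satisfy square function estimates exactly when it is $R$-analytic. For each $p\neq 2$ we construct an analytic contraction which is not $R$-analytic.
\end{abstract}

\maketitle

\section{Introduction.}
Let $(\Omega,\mu)$ be a $\sigma$-finite measure space, let $1<p<\infty$, and consider a contraction $T$ on the complex space $L^p(\Omega)$. When $T$ is positive, Akcoglu \cite{A} proved that
\begin{equation}\label{1Erg}
\Bignorm{\sup_{n\geq 0}\frac{1}{n+1}\Bigl|\sum_{k=0}^nT^kx\Bigr|}_p\lesssim\norm{x}_p,\qquad x\in L^p(\Omega).
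\end{equation}
The same holds when $T$ is contractively regular, that is, dominated by a positive contraction \cite{CRW,Pe}. Suppose in addition that $T$ is analytic, which means that $\sup_nn\norm{T^n-T^{n-1}}<\infty$. Extending work of Stein \cite{S1,S2}, Le Merdy and Xu \cite[Thms. 3.3 and 4.1]{LX1} then obtained
\begin{equation}\label{1Max}
\Bignorm{\sup_{n\geq 0}\,(n+1)^m\bigl|T^n(T-I)^mx\bigr|}_p\lesssim\norm{x}_p
\end{equation}
for every integer $m\geq 0$, and
\begin{equation}\label{1SF}
\Bignorm{\Bigl(\sum_{n\geq 0}(n+1)^{2m-1}\bigl|T^n(T-I)^mx\bigr|^2\Bigr)^{\frac12}}_p\lesssim\norm{x}_p
\end{equation}
for every integer $m\geq 1$.

These results have since been extended to variational inequalities and fractional orders \cite{LX2,CCL,AL} and to operators with finite peripheral spectrum \cite{PR}. Very recently, Ghorui, Hong and Ray \cite{GHR} proved (\ref{1Erg}) for all positive contractions on noncommutative $L^p$-spaces. To our knowledge, all known forms of (\ref{1Erg}) rest on positivity or domination. Without such an assumption the ergodic theorem fails for contractions on $L^2$ \cite{Bu,AS}, and for power bounded operators on every $L^p$ \cite{As}. The case of a general contraction on $L^p$ with $p\neq 2$ appears to have remained open.

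\bigskip
We prove that (\ref{1Erg}) holds for \emph{every} contraction on $L^p(\Omega)$ when $p\neq 2$, with a constant depending only on $p$ (Theorem \ref{4Main}). We deduce that for $p>2$, \emph{every} analytic contraction satisfies (\ref{1Max}) for all $m\geq 0$ (Theorem \ref{5Max}). This range cannot be enlarged. For $p=2$ the case $m=0$ fails, and for $p<2$ we construct an analytic contraction for which (\ref{1Max}) fails for every $m\geq 1$ (Theorem \ref{6Main}).

For square functions, the right assumption is $R$-analyticity, a property which analytic contractively regular operators possess by \cite{Bl}. An analytic contraction $T$ and its adjoint both satisfy (\ref{1SF}) if and only if $T$ is $R$-analytic (Theorem \ref{5SF}). In that case (\ref{1Max}) also holds for $p<2$ and all $m\geq 0$. The main step is that the negative generator of any contraction semigroup on $L^p(\Omega)$ has a bounded $\HI(\Sigma_\theta)$ functional calculus for all $\theta>\frac\pi2$ (Theorem \ref{5Calc}). This was known for contractively regular semigroups \cite{CRW,Du}; see \cite{Fa} for a survey of the surrounding questions. Our examples show that for $p\neq 2$, (\ref{1SF}) can fail for an analytic contraction. They also give a bounded analytic contraction semigroup on $L^p$ without maximal regularity.

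One case is left undecided: we do not know whether (\ref{1Max}) holds with $m=0$ when $p<2$ and $T$ is not $R$-analytic.

\bigskip
No dilation is used. In Section 3 we attach to a contraction semigroup an energy, which measures how far a function is from being invariant, and we show that the duality map of $L^p$ preserves it up to constants. In Section 4 we derive a chain rule for this energy when $p\neq 2$. It may be seen as a quantitative form of And\^o's argument \cite{An} that the range of a contractive projection is stable under certain nonlinear operations. The chain rule allows us to imitate the classical proof of Doob's inequality by means of the running maximum. Section 5 deals with analytic contractions and Section 6 with counterexamples.

We write $\lesssim$ and $\approx$ for inequalities and equivalences up to constants. In Sections 2--4 these constants depend only on $p$ and on explicitly fixed auxiliary parameters, never on the semigroup. Afterwards they may also depend on $m$ and on the analyticity or $R$-analyticity constants of $T$.

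\medskip
\section{Preliminaries.}
Let $p'$ be the conjugate number of $p$, and set
$$
q=\min\{p,p'\},\qquad \sigma=\frac{1}{2q'}.
$$
Thus $2,p,p'$ lie in $[q,q']$ and $\sigma\leq\frac14$. For a complex Hilbert space $H$ we write $L^p(H)=L^p(\Omega;H)$, and $|X|$ is the pointwise norm of $X\in L^p(H)$. Adjoints refer to the pairing $\langle X,V\rangle=\int(X|V)_H\,d\mu$. The duality map
$$
J\colon L^p(H)\to L^{p'}(H),\qquad JX=|X|^{p-2}X,
$$
is inverse to the duality map of $L^{p'}(H)$. By the Marcinkiewicz--Zygmund theorem, every bounded operator on $L^p(\Omega)$ extends to $L^p(H)$ with the same norm. We use the same letter for the extension. Suprema over a continuous parameter are lattice suprema.

Let $\Sigma_\theta=\{z\neq 0:|{\rm Arg}\,z|<\theta\}$. Let $\HI_0(\Sigma_\theta)$ be the space of holomorphic functions on $\Sigma_\theta$ which are $O(\min\{|z|^s,|z|^{-s}\})$ for some $s>0$. A sectorial operator $A$ has a bounded $\HI(\Sigma_\theta)$ functional calculus if $\norm{F(A)}\lesssim\norm{F}_\infty$ on that space \cite{CDMY}. A set $\mathcal F$ of operators on $L^p(\Omega)$ is $R$-bounded if
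$$
\Bignorm{\Bigl(\sum_k|U_kx_k|^2\Bigr)^{\frac12}}_p\leq C\Bignorm{\Bigl(\sum_k|x_k|^2\Bigr)^{\frac12}}_p
$$
for all finite families $U_k\in\mathcal F$, $x_k\in L^p(\Omega)$. We call $T$ $R$-analytic if $\{T^n\}_{n\geq0}$ and $\{n(T^n-T^{n-1})\}_{n\geq1}$ are $R$-bounded. Analytic and $R$-analytic operators are also called Ritt and $R$-Ritt operators. We will quote the following.

\begin{proposition}\label{2LM} \cite{LM}, \cite[Thms. 3.1 and 3.3]{AL}
Let $T$ be an analytic power bounded operator on $L^p(\Omega)$.
\begin{enumerate}
\item $T$ and $T^*$ both satisfy (\ref{1SF}) with $m=1$ if and only if $T$ is $R$-analytic and $I-T$ has a bounded $\HI(\Sigma_\theta)$ functional calculus for some $\theta<\pi$.
\item If $T$ is $R$-analytic, the left-hand sides of (\ref{1SF}), for $m\geq 1$, are pairwise equivalent.
\end{enumerate}
\end{proposition}

\bigskip
Our estimates are expressed through a shifted $N$-function in the sense of \cite{DE},
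$$
\beta(a,b)=\beta_p(a,b)=\int_0^b(a+s)^{p-2}s\,ds\ \approx\ (a+b)^{p-2}b^2,\qquad a,b\geq 0.
$$
It is convex and increasing in $b$. It is nondecreasing in $a$ if $p\geq 2$ and nonincreasing in $a$ if $p\leq 2$. Replacing $a$ by a comparable number changes it by a bounded factor. A change of variable gives
\begin{equation}\label{2Hom}
\lambda^q\beta(a,b)\leq\beta(a,\lambda b)\leq\lambda^{q'}\beta(a,b),\qquad\lambda\geq 1.
\end{equation}
These facts will often be used without mention.

\begin{lemma}\label{2Beta} Let $a,b,c\geq 0$ and $\xi,\eta\in H$.
\begin{enumerate}
\item $bc\lesssim\beta_p(a,b)+\beta_{p'}(a^{p-1},c)$.
\item $\beta(|\xi|,|\eta|)\lesssim|\xi+\eta|^p-|\xi|^p-p|\xi|^{p-2}\re(\eta|\xi)$.
\item If $p<2$ and $a\leq c$, then $\beta(a,b)\lesssim\beta(c,b)+c^p-a^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By homogeneity we may take $a\in\{0,1\}$. For $a=0$ this is Young's inequality. For $a=1$, note that $\beta_p(1,b)\approx b^2$ on $[0,1]$ and $\beta_p(1,b)\approx b^p$ on $[1,\infty)$. Young's inequality applies if $b$ and $c$ lie on the same side of $1$. Otherwise $bc\leq c^{p'}$ with $c\geq 1$, or $bc\leq b^p$ with $b\geq 1$.

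(2) The second derivative of $s\mapsto|\xi+s\eta|^p$ is at least $p\min\{1,p-1\}|\xi+s\eta|^{p-2}|\eta|^2$. Apply Taylor's formula and $\int_0^1(1-s)|\xi+s\eta|^{p-2}ds\gtrsim(|\xi|+|\eta|)^{p-2}$.

(3) If $c\leq 2a$, then $\beta(a,b)\approx\beta(c,b)$. Otherwise $c^p\lesssim c^p-a^p$ and $\beta(a,b)\lesssim b^p\lesssim\beta(c,b)+c^p$.
\end{proof}

\bigskip
We call a semigroup $T_r=e^{-rA}$ on $L^p(\Omega)$ \emph{admissible} if $A$ is bounded and $\norm{T_r}\leq e^{-\varepsilon r}$ for some $\varepsilon>0$. If $-A$ generates a strongly continuous contraction semigroup, then the Yosida approximants
\begin{equation}\label{2Yosida}
A_\varepsilon=\varepsilon I+A(I+\varepsilon A)^{-1}
\end{equation}
define admissible semigroups, and $e^{-rA_\varepsilon}\to e^{-rA}$ strongly as $\varepsilon\to 0$. For an admissible semigroup we set
\begin{equation}\label{2G}
G=A^\sigma=\frac{\sigma}{\Gamma(1-\sigma)}\int_0^\infty(I-T_r)\frac{dr}{r^{1+\sigma}},\qquad P_t=e^{-tG},\qquad Q_t=tGP_t.
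\end{equation}
The spectrum of $G$ is a compact subset of the open right half-plane. Hence $\norm{P_t}$ decays exponentially and
\begin{equation}\label{2Repro}
4\int_0^\infty Q_t^2\,\frac{dt}{t}=I.
\end{equation}

\begin{lemma}\label{2Kernel}
Let $\theta\in(\frac\pi2,\pi)$ and $c\in\Cdb$. Let $\psi$ be holomorphic on $\Sigma_\theta$, with $|\psi(z)|\lesssim(1+|z|)^{-2}$ and $|\psi(z)-c|\lesssim|z|^\sigma$. Then for every $t>0$ we have $\psi(t^{1/\sigma}A)=\int_0^\infty h_t(r)T_r\,dr$, where
$$
\int_0^\infty h_t=c,\qquad\int_0^\infty|h_t|\lesssim 1,\qquad|h_t(r)|\lesssim t\,r^{-1-\sigma}.
$$
\end{lemma}

\begin{proof}
By scaling we may take $t=1$. Let $\Gamma$ be the boundary of $\Sigma_{\theta'}$, oriented upwards, with $\frac\pi2<\theta'<\theta$. Put
\begin{equation}\label{2Laplace}
h(r)=\frac{1}{2\pi i}\int_\Gamma e^{rz}\psi(z)\,dz.
\end{equation}
Then $|h|\lesssim 1$. Since $\int_\Gamma e^{rz}dz=0$, we may replace $\psi$ by $\psi-c$ in (\ref{2Laplace}), which gives $|h(r)|\lesssim r^{-1-\sigma}$. By the theorems of Fubini and Cauchy, $\psi(\zeta)=\int_0^\infty h(r)e^{-r\zeta}dr$ for $\re\zeta>0$. This gives the formula for $\psi(A)$. Letting $\zeta\to 0$ gives $\int h=c$.
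\end{proof}

The lemma applies with $c=1$ to $P_t$. It applies with $c=0$ to $Q_t$, to $(t^{1/\sigma}A)^mQ_t$, and to $Q_tF(A)$ for $F$ in the unit ball of $\HI(\Sigma_\theta)$, uniformly in $F$ and $t$.

\medskip
\section{Energies and square functions on $L^p(\Omega)$.}
In this section and the next one, $(T_r)_{r\geq 0}$ is an admissible semigroup unless stated otherwise. For $X\in L^p(H)$ and a nonnegative $w\in L^p(\Omega)$, define
$$
e_w(X)=\int_0^\infty\beta\bigl(w,|X-T_rX|\bigr)\frac{dr}{r^{1+\sigma}},\qquad\E_w(X)=\int_\Omega e_w(X)\,d\mu.
$$
We drop the index when $w=|X|$. The functional $\E_w$ is convex. It is finite because $\norm{I-T_r}=O(\min\{r,1\})$. A star indicates the same objects for $(T_r^*)_{r\geq0}$ on $L^{p'}$, built with $\beta_{p'}$. Since $q$ and $\sigma$ do not change when $p$ is replaced by $p'$, every statement has a starred version.

In the situation of Lemma \ref{2Kernel} we have $cX-\psi(t^{1/\sigma}A)X=\int h_t(r)(X-T_rX)\,dr$. Jensen's inequality therefore gives the pointwise estimate
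\begin{equation}\label{3Jensen}
\beta\bigl(w,|cX-\psi(t^{1/\sigma}A)X|\bigr)\lesssim t\,e_w(X).
\end{equation}

\begin{proposition}\label{3Energy}
For every $X\in L^p(H)$,
\begin{equation}\label{3Dual}
\E(X)\approx\E^*(JX)
\end{equation}
and
\begin{equation}\label{3Total}
\int_0^\infty\E(P_tX)\,dt\lesssim\norm{X}_p^p.
\end{equation}
\end{proposition}

\begin{proof}
Set $\delta_r(X)=\re\langle X-T_rX,JX\rangle$ and $D(X)=\int_0^\infty\delta_r(X)r^{-1-\sigma}dr$. Lemma \ref{2Beta} (2) and the contractivity of $T_r$ give
\begin{equation}\label{3Conv}
\int_\Omega\beta\bigl(|X|,|X-T_rX|\bigr)d\mu\lesssim\norm{T_rX}_p^p-\norm{X}_p^p+p\,\delta_r(X)\leq p\,\delta_r(X).
\end{equation}
Thus $\E(X)\lesssim D(X)<\infty$. Moreover $\delta_r(X)=\re\langle X,JX-T_r^*JX\rangle=\delta_r^*(JX)$, so that $D(X)=D^*(JX)$.

For the reverse inequality, observe that $2(I-T_r)-(I-T_{2r})=(I-T_r)^2$. Hence
$$
2\delta_r(X)-\delta_{2r}(X)=\re\bigl\langle X-T_rX,\,JX-T_r^*JX\bigr\rangle.
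$$
Apply Lemma \ref{2Beta} (1) with $a=|X|$, after multiplying the first factor and dividing the second one by a large number. Using the starred version of (\ref{3Conv}), we obtain for every $\eta>0$
$$
2\delta_r(X)-\delta_{2r}(X)\leq C_\eta\int_\Omega\beta\bigl(|X|,|X-T_rX|\bigr)d\mu+\eta\,\delta_r(X).
$$
Integration against $r^{-1-\sigma}dr$ yields $(2-2^\sigma-\eta)D(X)\leq C_\eta\E(X)$. Therefore $\E\approx D$. Likewise $\E^*\approx D^*$, and (\ref{3Dual}) follows.

Finally, by (\ref{2G}),
$$
-\frac{d}{dt}\norm{P_tX}_p^p=p\re\langle GP_tX,JP_tX\rangle=\frac{p\,\sigma}{\Gamma(1-\sigma)}D(P_tX).
$$
Integrating in $t$ gives (\ref{3Total}).
\end{proof}

For $x\in L^p(\Omega)$, consider the Littlewood--Paley function
$$
g(x)=\Bigl(\int_0^\infty|Q_tx|^2\frac{dt}{t}\Bigr)^{\frac12}.
$$

\begin{proposition}\label{3SF}
Let $p\geq 2$ and $\theta\in(\frac\pi2,\pi)$. For every $F\in\HI(\Sigma_\theta)$ and $x\in L^p(\Omega)$,
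$$
\norm{g(F(A)x)}_p\lesssim\norm{F}_\infty\norm{x}_p\qquad\hbox{and}\qquad\int_0^\infty\norm{Q_tx}_p^p\,\frac{dt}{t}\lesssim\norm{x}_p^p.
$$
\end{proposition}

\begin{proof}
Since $p\geq 2$, we have $b^p+a^{p-2}b^2\lesssim\beta(a,b)$. Also $Q_{2t}=2Q_tP_t$. So (\ref{3Jensen}) gives $|Q_{2t}x|^p\lesssim t\,e(P_tx)$, and the second estimate follows from (\ref{3Total}).

For the first one, assume that $\norm{F}_\infty\leq 1$ and set $y=F(A)x$. Regard $Z=(Q_sy)_{s>0}$ as an element of $L^p(H)$ with $H=L^2((0,\infty),\frac{ds}{s})$. This is legitimate by admissibility, and $|Z|=g(y)$. Put $z_t^2=\int_{2t}^\infty|Q_sy|^2\frac{ds}{s}$. Then
$$
|P_tZ|^2=\int_t^\infty(s-t)|GP_sy|^2ds\geq\frac{z_t^2}{2}
\qquad\hbox{and}\qquad
g(y)^p=\frac p2\int_0^\infty z_t^{p-2}|Q_{2t}y|^2\frac{dt}{t}.
$$
Let $\lambda>0$ and $Y=(Z,\lambda x)\in L^p(H\oplus\Cdb)$. The last component of $Q_tF(A)P_tY$ is $\frac\lambda2Q_{2t}y$, and $z_t\lesssim|P_tY|$. By (\ref{3Jensen}),
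$$
\lambda^2z_t^{p-2}|Q_{2t}y|^2\lesssim\beta\bigl(|P_tY|,|Q_tF(A)P_tY|\bigr)\lesssim t\,e(P_tY).
$$
Integrating and applying (\ref{3Total}) to $Y$, we get
$$
\lambda^2\norm{g(y)}_p^p\lesssim\norm{Y}_p^p\lesssim\norm{g(y)}_p^p+\lambda^p\norm{x}_p^p,
$$
with constants independent of $\lambda$. It remains to take $\lambda$ large.
\end{proof}

\medskip
\section{The maximal ergodic theorem.}
We assume that $p\neq 2$ throughout this section. This assumption enters through the following chain rule.

\begin{proposition}\label{4Chain}
Let $X=(X_1,X_2)\in L^p(H_1\oplus H_2)$ and set $\rho=|X_2|^2/|X|^2$, with $\rho=0$ where $X=0$. For every $\varphi\in C^\infty([0,1])$,
$$
\E_{|X|}\bigl(\varphi(\rho)X\bigr)+\E^*_{|JX|}\bigl(\varphi(\rho)JX\bigr)\leq C(p,\varphi)\,\E(X).
$$
\end{proposition}

\begin{proof}
\emph{Step 1.} Fix $Y\in L^p(H)$. For a measurable $u\colon\Omega\to\Cdb$ with $|u|=1$, set $N(u)=\E(uY)$. We claim that
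\begin{equation}\label{4Prod}
N(uv)\lesssim N(1)+N(u)+N(v).
\end{equation}
For $|z|<1$ we have $J(1+z)=(1+z)^{p/2}(1+\bar z)^{p/2-1}$. Expanding at $0$, we find that
$$
c(a):=\frac{1}{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}e^{-i(s+t)}J(1+ae^{is}+ae^{it})\,ds\,dt=\frac p2\Bigl(\frac p2-1\Bigr)a^2+O(a^3).
$$
As $p\neq 2$, we can fix $a\in(0,\frac14)$ with $c(a)\neq 0$. Let $Y_{s,t}=(1+ae^{is}u+ae^{it}v)Y$. Then $|Y_{s,t}|\approx|Y|$, so (\ref{3Dual}) and convexity give
$$
\E^*_{|JY|}(JY_{s,t})\approx\E^*(JY_{s,t})\approx\E(Y_{s,t})\approx\E_{|Y|}(Y_{s,t})\lesssim N(1)+N(u)+N(v).
$$
By translation invariance in $s$ and $t$, the average of $e^{-i(s+t)}JY_{s,t}$ equals $c(a)\,uv\,JY=c(a)J(uvY)$. Hence $\E^*(J(uvY))\lesssim N(1)+N(u)+N(v)$, and (\ref{4Prod}) follows from (\ref{3Dual}).

Write $u^k=u^{\lfloor k/2\rfloor}u^{\lceil k/2\rceil}$ and iterate (\ref{4Prod}). This gives $\gamma=\gamma(p)$ such that
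\begin{equation}\label{4Power}
N(u^k)\lesssim(1+|k|)^\gamma\bigl(N(1)+N(u)\bigr)
\end{equation}
for $k\geq 0$. Applying this to $uY$ and $\bar u$ in place of $Y$ and $u$, we obtain (\ref{4Power}) for all $k\in\Zdb$.

\smallskip
\emph{Step 2.} Let $\Lambda=I_{H_1}\oplus 2I_{H_2}$ and $V=JX$. The operator $\Lambda$ commutes with $T_r$ and $T_r^*$, and $|\Lambda X|\approx|X|$. Hence $\E^*(J\Lambda X)\approx\E(\Lambda X)\lesssim\E(X)$. Now
$$
\Lambda^{-1}J\Lambda X=\kappa V,\qquad\hbox{where}\quad\kappa=(1+3\rho)^{\frac{p-2}{2}}.
$$
Consequently $\E^*_{|V|}(\kappa V)\lesssim\E(X)$. Set
$$
Y=(1-i\kappa)V,\qquad u=\frac{1+i\kappa}{1-i\kappa}.
$$
Since $\kappa$ is real and bounded, $|u|=1$ and $|Y|\approx|V|$. Both $Y$ and $uY$ are linear combinations of $V$ and $\kappa V$, so $\E^*(Y)+\E^*(uY)\lesssim\E(X)$. The starred version of (\ref{4Power}) gives
$$
\E^*_{|V|}(u^kY)\lesssim(1+|k|)^\gamma\,\E(X),\qquad k\in\Zdb.
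$$
Because $p\neq 2$, the map $\rho\mapsto u$ is a diffeomorphism from $[0,1]$ onto a proper arc of the unit circle. Extend $\varphi(\rho)/(1-i\kappa)$, viewed as a function of $u$, to a smooth function on the circle. Its Fourier coefficients $c_k$ decrease rapidly and depend only on $p$ and $\varphi$, and $\varphi(\rho)V=\sum_kc_ku^kY$. By convexity and Fatou's lemma, $\E^*_{|V|}(\varphi(\rho)V)\lesssim\E(X)$.

The ratio $\rho$ is the same for $V$ as for $X$. Exchanging the roles of $p$ and $p'$ therefore gives $\E_{|X|}(\varphi(\rho)X)\lesssim\E^*(V)\approx\E(X)$.
\end{proof}

\bigskip
Fix $x\in L^p(\Omega)$. Let $L\geq 4$ be a number depending only on $p$, to be chosen in the proof of Lemma \ref{4Run}. For each $n\in\Zdb$, pick $t_n\in[L^{-n},2L^{-n}]$ such that $x_n=P_{t_n}x$ satisfies
$$
t_n\E(x_n)\leq 2\int_{L^{-n}}^{2L^{-n}}\E(P_tx)\,dt.
$$
Define a function $v_n\geq 0$ by the equation $\beta(|x_n|,v_n)=t_n\,e(x_n)$. By (\ref{3Total}),
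\begin{equation}\label{4Sum}
\sum_n\int_\Omega\beta(|x_n|,v_n)\,d\mu=\sum_nt_n\E(x_n)\lesssim\norm{x}_p^p.
\end{equation}
If $2t_k\leq s\leq 2t_{k-1}$, then $s-t_k\approx t_k$, $P_sx=P_{s-t_k}x_k$ and $Q_sx=\frac{s}{s-t_k}Q_{s-t_k}x_k$. Thus (\ref{3Jensen}) and (\ref{2Hom}) imply
\begin{equation}\label{4Local}
|P_sx-x_k|+|Q_sx|\lesssim v_k,\qquad 2t_k\leq s\leq 2t_{k-1}.
\end{equation}
For every $\eta\in(0,1)$ we also have
\begin{equation}\label{4v}
v_n^p\leq\eta^p|x_n|^p+C_\eta\,\beta(|x_n|,v_n),
\end{equation}
as one sees by considering the cases $v_n\leq\eta|x_n|$ and $v_n>\eta|x_n|$.

The next lemma provides a substitute for the running maximum of a martingale.

\begin{lemma}\label{4Run}
Let $n_0\in\Zdb$. There exist a nondecreasing sequence $(w_n)_{n\geq n_0}$ of nonnegative functions, with limit $w\in L^p(\Omega)$, and functions $V_n\in L^{p'}(\Omega)$, $n\geq n_0$, such that:
\begin{enumerate}
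\item $|x_n|\lesssim w_n$;
\item $x_n\overline{V_n}\geq 0$, $\ \sum_nx_n\overline{V_n}\approx w^p$ and $\sum_n|V_n|\approx w^{p-1}$;
\item $\sum_nt_n\,\E^*_{w_n^{p-1}}(V_n)\lesssim\norm{x}_p^p$.
\end{enumerate}
The constants do not depend on $n_0$.
\end{lemma}

\begin{proof}
We work in $L^q$, where $q<2$. Set $y_n=x_n$ and $\widetilde\E=\E$ if $p<2$. Set $y_n=Jx_n$ and $\widetilde\E=\E^*$ if $p>2$. In both cases $|x_n|=|y_n|^{q/p}$ and $\widetilde\E(y_n)\approx\E(x_n)$.

Fix a smooth $\varphi\colon[0,1]\to[0,1]$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[\frac34,1]$. Starting from $X_{n_0-1}=0$, define vector-valued functions recursively by
$$
Y_n=(X_{n-1},y_n),\qquad\rho_n=\frac{|y_n|^2}{|Y_n|^2},\qquad\varphi_n=\varphi(\rho_n),\qquad X_n=(X_{n-1},\varphi_ny_n).
$$
Then put
$$
w_n=|X_n|^{q/p},\qquad V_n=\varphi_n^2\,Jx_n.
$$

We have $\frac12|Y_n|\leq|X_n|\leq|Y_n|$, which gives (1). Where $\varphi_n\neq 0$, we have $|y_n|\approx|X_n|$, that is, $|x_n|\approx w_n$. Elsewhere $w_n=w_{n-1}$. Therefore
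$$
w\lesssim\sup_{n\geq n_0}|x_n|\leq\sum_{j\geq 0}\frac{t_{n_0}^j}{j!}|G^jx|\in L^p(\Omega).
$$
Since $|X_n|^2-|X_{n-1}|^2\approx\varphi_n^2|X_n|^2$, we have $w_n^\gamma-w_{n-1}^\gamma\approx\varphi_n^2|x_n|^\gamma$ for each fixed $\gamma>0$. Summing with $\gamma=p$ and with $\gamma=p-1$ gives (2).

The components of $X_n$ are components of $Y_n$ or of $\varphi(\rho_n)Y_n$, and $|X_n|\approx|Y_n|$. So Proposition \ref{4Chain} yields $\widetilde\E(X_n)\lesssim\widetilde\E(Y_n)$. As $\beta_q$ is nonincreasing in its first variable, we also have $\widetilde\E(Y_n)\lesssim\widetilde\E(X_{n-1})+\widetilde\E(y_n)$. Hence, with $Y_{n_0-1}=0$,
$$
\widetilde\E(Y_n)\leq C_0\bigl(\widetilde\E(Y_{n-1})+\E(x_n)\bigr),
$$
where $C_0\geq 1$ depends only on $p$ and not on $L$. We choose $L=4C_0$. Then $C_0t_n\leq\frac12t_{n-1}$, and summation gives
$$
\sum_nt_n\widetilde\E(Y_n)\leq 2C_0\sum_nt_n\E(x_n)\lesssim\norm{x}_p^p.
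$$

If $p>2$, then $V_n$ is the last component of $\varphi(\rho_n)^2Y_n$, and $w_n^{p-1}\approx|Y_n|$. If $p<2$, then $V_n$ is the last component of $\varphi(\rho_n)^2\rho_n^{(p-2)/2}JY_n$, and $w_n^{p-1}\approx|JY_n|$. In both cases the multiplier is a smooth function of $\rho_n$. Proposition \ref{4Chain} gives $\E^*_{w_n^{p-1}}(V_n)\lesssim\widetilde\E(Y_n)$, whence (3).
\end{proof}

\begin{proposition}\label{4Poisson}
We have
$$
\Bignorm{\sup_{n\in\Zdb}\,(|x_n|+v_n)}_p+\Bignorm{\sup_{t>0}\,(|P_tx|+|Q_tx|)}_p\lesssim\norm{x}_p.
$$
\end{proposition}

\begin{proof}
By (\ref{4Sum}), (\ref{4Local}) and (\ref{4v}), it suffices to bound $\sup_n|x_n|$. For this it is enough to show that $\norm{w}_p\lesssim\norm{x}_p$ in Lemma \ref{4Run}. All sums below run over $n\geq n_0$.

We first claim that
\begin{equation}\label{4Xi}
\Xi:=\sum_n\int_0^{t_n}\Bigl(\frac{s}{t_n}\Bigr)^\sigma\int_\Omega\beta(w_n,|Q_sx|)\,d\mu\,\frac{ds}{s}\lesssim\norm{w}_p^p+\norm{x}_p^p.
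\end{equation}
If $p>2$, then $\beta(w_n,b)\lesssim w^{p-2}b^2+b^p$. Also $\sum_{n:\,t_n\geq s}(s/t_n)^\sigma\lesssim 1$. By H\"older's inequality and Proposition \ref{3SF}, $\Xi\lesssim\norm{w}_p^{p-2}\norm{x}_p^2+\norm{x}_p^p$.

If $p<2$, each $s\leq t_n$ lies in $[2t_k,2t_{k-1}]$ for some $k>n$. By (\ref{4Local}), Lemma \ref{2Beta} (3) and Lemma \ref{4Run} (1),
$$
\beta(w_n,|Q_sx|)\lesssim\beta(w_k,v_k)+w_k^p-w_n^p\lesssim\beta(|x_k|,v_k)+w_k^p-w_n^p.
$$
Thus
$$
\Xi\lesssim\sum_{n<k}L^{-\sigma(k-n)}\Bigl(t_k\E(x_k)+\sum_{n<j\leq k}\bigl(\norm{w_j}_p^p-\norm{w_{j-1}}_p^p\bigr)\Bigr)\lesssim\norm{x}_p^p+\norm{w}_p^p.
$$
This proves (\ref{4Xi}).

Now write
$$
x_n=x-(I-P_{t_n})x_n-(I-P_{t_n})^2x.
$$
By (\ref{3Jensen}) we have $|(I-P_{t_n})x_n|\lesssim v_n$. Fix $\eta\in(0,1)$. Lemma \ref{4Run} (1) and (2), together with (\ref{4Sum}) and (\ref{4v}), give
\begin{equation}\label{4First}
\sum_n\bigl|\langle x-(I-P_{t_n})x_n,V_n\rangle\bigr|\lesssim\bigl(C_\eta\norm{x}_p+\eta\norm{w}_p\bigr)\norm{w}_p^{p-1}.
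\end{equation}
For the remaining term, we use $(I-P_t)^2=2\int_0^t(I-P_s)Q_s\frac{ds}{s}$, so that
$$
\bigl|\langle(I-P_{t_n})^2x,V_n\rangle\bigr|\leq 2\int_0^{t_n}\int_\Omega|Q_sx|\,|V_n-P_s^*V_n|\,d\mu\,\frac{ds}{s}.
$$
Let $\lambda=\eta(s/t_n)^\sigma\leq 1$. By Lemma \ref{2Beta} (1), (\ref{2Hom}) and the starred version of (\ref{3Jensen}),
\begin{align*}
|Q_sx|\,|V_n-P_s^*V_n|&\lesssim\beta_p\bigl(w_n,\lambda|Q_sx|\bigr)+\beta_{p'}\bigl(w_n^{p-1},\lambda^{-1}|V_n-P_s^*V_n|\bigr)\\
&\lesssim\lambda\,\beta_p(w_n,|Q_sx|)+\lambda^{-q'}s\,e^*_{w_n^{p-1}}(V_n).
\end{align*}
Since $\sigma q'=\frac12$, we have $\int_0^{t_n}\lambda^{-q'}ds=2\eta^{-q'}t_n$. Lemma \ref{4Run} (3) then gives
\begin{equation}\label{4Second}
\sum_n\bigl|\langle(I-P_{t_n})^2x,V_n\rangle\bigr|\lesssim\eta\,\Xi+C_\eta\norm{x}_p^p.
\end{equation}
Recall that $\norm{w}_p^p\approx\sum_n\langle x_n,V_n\rangle$. Combining (\ref{4Xi}), (\ref{4First}) and (\ref{4Second}), we get
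$$
\norm{w}_p^p\lesssim\eta\norm{w}_p^p+C_\eta\bigl(\norm{x}_p\norm{w}_p^{p-1}+\norm{x}_p^p\bigr).
$$
Since $\norm{w}_p<\infty$, taking $\eta$ small completes the proof.
\end{proof}

\begin{theorem}\label{4Main}
Let $1<p<\infty$ with $p\neq 2$. The following hold with constants depending only on $p$.
\begin{enumerate}
\item Every strongly continuous contraction semigroup $(T_r)_{r\geq 0}$ on $L^p(\Omega)$ satisfies
$$
\Bignorm{\sup_{s>0}\frac1s\Bigl|\int_0^sT_rx\,dr\Bigr|}_p\lesssim\norm{x}_p,\qquad x\in L^p(\Omega).
$$
\item Every contraction $T$ on $L^p(\Omega)$ satisfies (\ref{1Erg}). Moreover $\frac{1}{n+1}\sum_{k=0}^nT^kx$ converges almost everywhere for every $x\in L^p(\Omega)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) It is enough to treat finitely many $s$ at a time. By (\ref{2Yosida}) we may therefore assume that the semigroup is admissible. Set $\M_s=\frac1s\int_0^sT_r\,dr$. Given $s>0$, choose $n$ with $t_n\leq s^\sigma<t_{n-1}$ and write
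\begin{equation}\label{4Dec}
\M_sx=\M_sx_n+\sum_{k>n}\M_s(x_k-x_{k-1}).
\end{equation}
Jensen's inequality gives $\beta(|x_n|,|x_n-\M_sx_n|)\leq s^\sigma e(x_n)\lesssim t_ne(x_n)$. Hence $|\M_sx_n|\lesssim|x_n|+v_n$.

Let $k>n$ and $\alpha=t_ks^{-\sigma}$, so that $\alpha\leq 2L^{n-k}$. We have $x_k-x_{k-1}=(I-P_u)x_k$ with $u=t_{k-1}-t_k\approx t_k$. By Lemma \ref{2Kernel}, $P_u=\int h(r)T_r\,dr$ with $\int h=1$ and $|h(r)|\lesssim\nu(r):=t_kr^{-1-\sigma}$. Therefore
$$
\M_s(I-P_u)=\int_0^\infty\kappa(r)T_r\,dr,\qquad\kappa=\frac1s\bigl(1_{[0,s]}-1_{[0,s]}*h\bigr),\qquad\int_0^\infty\kappa=0.
$$
Explicitly, $\kappa(r)=\frac1s\int_r^\infty h$ for $r<s$ and $\kappa(r)=-\frac1s\int_{r-s}^rh$ for $r>s$. Up to a constant, $|\kappa(r)|$ is thus bounded by
$$
\frac{t_k}{s\,r^\sigma}\ \hbox{ on }(0,s),\qquad\frac{t_k}{s\,(r-s)^\sigma}\ \hbox{ on }(s,2s),\qquad\nu(r)\ \hbox{ on }(2s,\infty).
$$
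Since $\sigma q'<1$ and $\nu\gtrsim t_ks^{-1-\sigma}$ on $(0,2s)$, it follows that
$$
\int_0^\infty|\kappa|\lesssim\alpha,\qquad\int_0^\infty|\kappa|^{q'}\nu^{1-q'}\lesssim\alpha.
$$
At a point of $\Omega$ where $v_k>0$, let $f(r)=|x_k-T_rx_k|/v_k$. By (\ref{2Hom}) and the definition of $v_k$, we have $\int_{\{f>1\}}f^q\nu\leq 1$. H\"older's inequality gives
$$
|\M_s(x_k-x_{k-1})|\leq v_k\int_0^\infty|\kappa|f\lesssim(\alpha+\alpha^{1/q'})\,v_k\lesssim L^{-(k-n)/q'}v_k.
$$
Where $v_k=0$, the left-hand side vanishes. So (\ref{4Dec}) yields $|\M_sx|\lesssim\sup_k(|x_k|+v_k)$, and we conclude by Proposition \ref{4Poisson}.

(2) On $L^p([0,1)\times\Omega)=L^p([0,1);L^p(\Omega))$, define
$$
(T_rf)(u)=T^{\lfloor u+r\rfloor}f\bigl(u+r-\lfloor u+r\rfloor\bigr).
$$
This is a strongly continuous contraction semigroup. For the constant function $f=x$ and an integer $N\geq 1$,
$$
(\M_Nf)(u)=\frac1N\sum_{k=0}^{N-1}T^kx+\frac uN(T^Nx-x).
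$$
Moreover $\sum_N\norm{T^Nx/N}_p^p\lesssim\norm{x}_p^p$. Hence (\ref{1Erg}) follows from (1). The last estimate also shows that $T^Nx/N\to 0$ almost everywhere. So the averages converge almost everywhere on ${\rm Ker}(I-T)+{\rm Ran}(I-T)$. This subspace is dense by the Mean Ergodic Theorem, and Banach's principle applies.
\end{proof}

\begin{remark}\label{4Two}
The exclusion of $p=2$ is necessary, for the following classical reason (see \cite{Bu}). By Menshov's theorem, there are finite orthonormal systems $(\phi_k)$ and unit vectors $x=\sum_ka_k\phi_k$ for which $\norm{\max_j|\sum_{k\geq j}a_k\phi_k|}_2$ is arbitrarily large. Let $T\phi_k=\lambda_k\phi_k$, and let $T=0$ on the orthogonal complement of the system. If $\lambda_k\in(0,1)$ increases to $1$ fast enough, each tail sum is close to $T^nx$ and to $\frac{1}{n+1}\sum_{k\leq n}T^kx$ for a suitable $n$. A direct sum of such operators is an analytic contraction for which (\ref{1Erg}) fails, as does (\ref{1Max}) with $m=0$.
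\end{remark}

\medskip
\section{Functional calculus and analytic contractions.}
We now allow any $1<p<\infty$.

\begin{theorem}\label{5Calc}
Let $-A$ generate a strongly continuous contraction semigroup on $L^p(\Omega)$. Then $A$ has a bounded $\HI(\Sigma_\theta)$ functional calculus for every $\theta\in(\frac\pi2,\pi)$, with a constant depending only on $p$ and $\theta$.
\end{theorem}

\begin{proof}
Let $F\in\HI_0(\Sigma_\theta)$. Formula (\ref{2Laplace}) with $\psi=F$ defines an integrable function $h$, and $F(A)=\int h(r)e^{-rA}dr$. Hence $F(A_\varepsilon)\to F(A)$ strongly, with $A_\varepsilon$ as in (\ref{2Yosida}). We may therefore assume that the semigroup is admissible.

We first check that $\norm{g(x)}_p\lesssim\norm{x}_p$ when $p<2$, following Stein's method \cite[Chap. II]{S2}. Let $w=\sup_t(|P_tx|+|Q_tx|)$. By (\ref{3Jensen}),
$$
w^{p-2}|Q_{2t}x|^2\lesssim\beta\bigl(|P_tx|,|Q_tP_tx|\bigr)\lesssim t\,e(P_tx).
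$$
Hence $g(x)^2\lesssim w^{2-p}\int_0^\infty e(P_tx)\,dt$. H\"older's inequality, (\ref{3Total}) and Proposition \ref{4Poisson} give the estimate. For $p\geq 2$ it is contained in Proposition \ref{3SF}.

By duality it suffices to prove the theorem for $p\geq 2$. Let $g^*$ be the Littlewood--Paley function of the adjoint semigroup. For $x\in L^p(\Omega)$ and $y\in L^{p'}(\Omega)$, (\ref{2Repro}) and Proposition \ref{3SF} yield
$$
|\langle F(A)x,y\rangle|\leq 4\norm{g(F(A)x)}_p\norm{g^*(y)}_{p'}\lesssim\norm{F}_\infty\norm{x}_p\norm{y}_{p'}.\qedhere
$$
\end{proof}

For an integer $m\geq 1$ and $s\geq 2$, set
$$
S_{m,s}(x)=\Bigl(\sum_{n\geq 0}(n+1)^{ms-1}\bigl|T^n(T-I)^mx\bigr|^s\Bigr)^{\frac1s}.
$$
Part (2) below is in the spirit of the estimates derived from uniform convexity in \cite{HN,X}.

\begin{theorem}\label{5SF}
Let $T$ be an analytic contraction on $L^p(\Omega)$.
\begin{enumerate}
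\item $T$ and $T^*$ satisfy (\ref{1SF}) for every $m\geq 1$ if and only if $T$ is $R$-analytic.
\item If $p\geq 2$, then $\norm{S_{m,p}(x)}_p\lesssim\norm{x}_p$ for every $m\geq 1$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The operator $T-I$ generates the contraction semigroup $e^{-r}e^{rT}$, and $R$-analyticity passes to the adjoint. Combine Theorem \ref{5Calc} with Proposition \ref{2LM}.

(2) The operators $aT$, $0<a<1$, are analytic with a uniform constant. By Fatou's lemma we may thus assume that $\norm{T}<1$. Then $A=I-T$ defines an admissible semigroup. By analyticity, $\norm{T^nA^j}\lesssim(n+1)^{-j}$ for each fixed integer $j\geq 0$. We claim that
$$
(n+1)^m\norm{T^nA^mQ_t}\lesssim\kappa(n,t):=\min\Bigl\{\frac{t}{(n+1)^\sigma},\frac{(n+1)^\sigma}{t}\Bigr\}.
$$
Indeed (\ref{2G}) implies $\norm{Gy}_p\lesssim\norm{y}_p^{1-\sigma}\norm{Ay}_p^\sigma$. Hence $\norm{T^nA^mQ_t}\lesssim t(n+1)^{-m-\sigma}$, which settles the case $t\leq(n+1)^\sigma$. In the other case we use $\norm{A^mQ_t}\lesssim t^{-m/\sigma}$, which follows from Lemma \ref{2Kernel}.

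Both $\int_0^\infty\kappa(n,t)\frac{dt}{t}$ and $\sum_n\frac{\kappa(n,t)}{n+1}$ are uniformly bounded. By (\ref{2Repro}) and Jensen's inequality,
$$
\norm{S_{m,p}(x)}_p^p\lesssim\sum_n\frac{1}{n+1}\Bigl(\int_0^\infty\kappa(n,t)\norm{Q_tx}_p\frac{dt}{t}\Bigr)^p\lesssim\int_0^\infty\norm{Q_tx}_p^p\frac{dt}{t}.
$$
Proposition \ref{3SF} finishes the proof.
\end{proof}

\begin{theorem}\label{5Max}
Let $T$ be an analytic contraction on $L^p(\Omega)$. Assume either that $p\geq 2$ or that $T$ is $R$-analytic. Then (\ref{1Max}) holds for every $m\geq 1$. If $p\neq 2$, it also holds for $m=0$, and $T^nx$ converges almost everywhere for every $x\in L^p(\Omega)$.
\end{theorem}

\begin{proof}
Take $s=p$ in the first case and $s=2$ in the second. By Theorem \ref{5SF}, $\norm{S_{m,s}(x)}_p\lesssim\norm{x}_p$ for all $m\geq 1$. We use summation by parts as in \cite{S1,LX1}. For any sequence $(b_n)_{n\geq0}$ and any $n\geq 1$,
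$$
b_n=\frac1n\sum_{k=0}^{n-1}b_k+\frac1n\sum_{k=1}^nk(b_k-b_{k-1}).
$$
By Jensen's inequality, the last term has modulus at most $(\sum_kk^{s-1}|b_k-b_{k-1}|^s)^{1/s}$. Take $b_n=(n+1)^mT^n(T-I)^mx$.

For $m=0$, this bounds $|T^nx|$ by an ergodic average plus $S_{1,s}(x)$, and Theorem \ref{4Main} applies. For $m\geq 1$, we have $\frac1n\sum_{k<n}|b_k|\leq S_{m,s}(x)$ and
$$
|b_k-b_{k-1}|\lesssim k^m|T^{k-1}(T-I)^{m+1}x|+k^{m-1}|T^{k-1}(T-I)^mx|.
$$
Therefore $\sup_n|b_n|\lesssim S_{m,s}(x)+S_{m+1,s}(x)$.

Finally $\sum_n\norm{T^n(I-T)}^p<\infty$. Hence $T^nx$ converges almost everywhere on ${\rm Ker}(I-T)+{\rm Ran}(I-T)$, and Banach's principle applies again.
\end{proof}

\medskip
\section{Counterexamples.}
The aim of this section is the following result.

\begin{theorem}\label{6Main}
Let $1<p<2$. There is an analytic contraction $T$ on some space $L^p(\Omega)$ with the following properties.
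\begin{enumerate}
\item The maximal inequality (\ref{1Max}) fails for every $m\geq 1$.
\item The estimate (\ref{1SF}) with $m=1$ fails for $T$ on $L^p(\Omega)$, and also for $T^*$ on $L^{p'}(\Omega)$. In particular, neither $T$ nor $T^*$ is $R$-analytic.
\end{enumerate}
\end{theorem}

We fix $p<2$. Let $\Omega_0=[-1,1]$ with normalized Lebesgue measure, and let $\Edb$ be the expectation, regarded also as a projection onto the constants. We call a function $h$ on $\Omega_0$ \emph{normalized} if it is real, odd, finitely valued and $\norm{h}_2=1$. The building block is an operator which is small on $L^p$ but close to a shift on $L^2$.

\begin{lemma}\label{6Block}
There is a constant $c=c(p)\in(0,1)$ with the following property. For every $N\geq 1$ and $\varepsilon\in(0,\frac12)$, there are disjointly supported normalized functions $h_0,\ldots,h_N$ such that the operator
$$
Ky=c\,\Edb(yh_1)h_0+(1-\varepsilon)\sum_{j=2}^N\Edb(yh_j)h_{j-1}
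$$
satisfies $\norm{K}\leq\frac12$ and $\norm{\Edb+K}\leq 1$ on $L^p(\Omega_0)$. Moreover $|h_0|=\sqrt M$ on a set of measure $1/M$, for some integer $M$.
\end{lemma}

\begin{proof}
Let $\Phi(u)=(|1+u|^p+|1-u|^p-2)/2p$. Then $\Phi(u)=\frac{p-1}{2}u^2+O(u^4)$ at $0$, and $\Phi(u)\leq C_p\min\{u^2,|u|^p\}$. For a normalized $h$ and real $s,t$, set
\begin{gather*}
\Phi_h(s)=\frac{\norm{1+sh}_p^p-1}{p}=\Edb\,\Phi(sh),\qquad\Psi_h(t)=\frac{\norm{1+th}_{p'}^{p'}-1}{p'},\\
L_h(s)=\sup_t\bigl(st-\Psi_h(t)\bigr).
\end{gather*}
We have $\Psi_h(t)\sim\frac{p'-1}{2}t^2$ at $0$ and $\Psi_h(t)=O(|t|^{p'})$ at infinity. Since $(p-1)(p'-1)=1$, there are $s_h,c_h>0$ such that
\begin{equation}\label{6Leg}
L_h(s)\geq(1-\varepsilon)\tfrac{p-1}{2}s^2\quad\hbox{if }|s|\leq s_h,\qquad L_h(s)\geq c_h|s|^p\quad\hbox{if }|s|\geq s_h.
\end{equation}

Choose $c$ with $C_pc^2\leq\frac{p-1}{4}$. Then every normalized $h$ satisfies $\Phi_h(cs)\leq(1-\varepsilon)\frac{p-1}{2}s^2$. Next, there are normalized functions $h$ with support of arbitrarily small measure such that
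\begin{equation}\label{6Spread}
\Phi_h(s)\leq(1+\varepsilon)\tfrac{p-1}{2}s^2\qquad\hbox{for all real }s.
\end{equation}
Indeed, the set where $\Phi(u)>(1+\frac\varepsilon2)\frac{p-1}{2}u^2$ is contained in $\{a\leq|u|\leq b\}$ for some $0<a<b$. Take $R>b/a$. Let $|h|$ take the nonzero values $R^i$, $i_0<i\leq i_0+n$, each level contributing $1/n$ to $\Edb h^2$. For a given $s$, at most one of the numbers $|s|R^i$ lies in $[a,b]$, and that level contributes at most $C_ps^2/n$ to $\Phi_h(s)$. So (\ref{6Spread}) holds for $n$ large, and the support is small for $i_0$ large.

Write $\lambda_1=c$ and $\lambda_j=1-\varepsilon$ for $j\geq 2$. We choose $h_N,\ldots,h_1$ successively, with disjoint supports and satisfying (\ref{6Spread}). Then we choose $h_0$ as in the statement. As $p<2$, the norm $\norm{h_{j-1}}_p$ tends to $0$ with the measure of the support. So at each step we can arrange that
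$$
C_p\norm{h_{j-1}}_p^p\leq c_{h_j}\qquad\hbox{and}\qquad\norm{h_j}_{p'}\norm{h_{j-1}}_p\leq\frac{1}{2N}.
$$
The second condition gives $\norm{K}\leq\frac12$. The first one, with (\ref{6Leg}), (\ref{6Spread}) and the choice of $c$, gives
$$
\Phi_{h_{j-1}}(\lambda_js)\leq L_{h_j}(s)\qquad\hbox{for all real }s.
$$

Let $y$ be real with $\Edb y=1$, and put $s_j=\Edb(yh_j)$. Apply Young's inequality to $y$ and $1+\sum_{j\geq 1}t_jh_j$. Since the supports are disjoint, this gives
$$
\frac{\norm{y}_p^p}{p}\geq\frac1p+\sum_{j=1}^N\bigl(s_jt_j-\Psi_{h_j}(t_j)\bigr).
$$
Taking the supremum over the $t_j$, we get
$$
\frac{\norm{y}_p^p}{p}\geq\frac1p+\sum_{j=1}^NL_{h_j}(s_j)\geq\frac1p+\sum_{j=1}^N\Phi_{h_{j-1}}(\lambda_js_j)=\frac{\norm{(\Edb+K)y}_p^p}{p}.
$$
By homogeneity and continuity, $\Edb+K$ is a contraction on the real space $L^p(\Omega_0)$. Its complexification has the same norm.
\end{proof}

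\begin{proof}[Proof of Theorem \ref{6Main}]
Fix $m\geq 1$ and $\Theta>0$. We construct a contraction with an absolute analyticity constant for which the best constant in (\ref{1Max}) is $\gtrsim\Theta$. When $m=1$, the same will be true of (\ref{1SF}), for both $T$ and $T^*$. The $\ell^p$-direct sum of these operators over all integers $m,\Theta\geq1$ then proves the theorem, in view of Proposition \ref{2LM} and Theorem \ref{5SF}.

\smallskip
\emph{The operator.} Let $K$ be given by Lemma \ref{6Block} and set $B=I-\Edb-K$. The semigroup $e^{-tB}$ is contractive on $L^p(\Omega_0)$, and also on $L^2(\Omega_0)$ because $1,h_0,\ldots,h_N$ are orthonormal. Since $\Edb K=K\Edb=0$, we have
$$
Be^{-tB}=e^{-t}(I-K)e^{tK}(I-\Edb).
$$
Hence $\norm{Be^{-tB}}\leq 3e^{-t/2}$ on $L^p(\Omega_0)$. On $\Omega=\Omega_0^{\mathbb N}$, let $B_k$ denote $B$ acting in the $k$-th variable, and set
$$
A=\sum_{k\geq 1}2^{-k}B_k,\qquad T=e^{-A}.
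$$
Then $e^{-tA}=\prod_ke^{-t2^{-k}B_k}$ is a contraction on $L^p(\Omega)$, and
$$
\norm{Ae^{-tA}}\leq 3\sum_k2^{-k}e^{-t2^{-k-1}}\lesssim\frac1t.
$$
So $T$ is analytic with an absolute constant. For a function $y$ on $\Omega_0$, write $y^{(k)}(\omega)=y(\omega_k)$. Since $B1=0$, we have $e^{-tA}y^{(k)}=(e^{-t2^{-k}B}y)^{(k)}$. The same holds for the adjoints.

\smallskip
\emph{The parameters.} The space $W={\rm Span}\{h_0,\ldots,h_N\}$ is invariant under $B$ and $B^*$. On $W$ we have $(-tB)^me^{-tB}=\gamma(K)$, where
$$
\gamma(z)=t^m(z-1)^me^{t(z-1)}=\sum_{j\geq 0}\gamma_jz^j.
$$
Thus $\Edb(h_0\,\gamma(K)h_j)=c(1-\varepsilon)^{j-1}\gamma_j$ for $1\leq j\leq N$. For $t\geq1$ we have $|\gamma(e^{i\theta})|^2\approx t^m$ on $t^{-1/2}\leq\theta\leq 2t^{-1/2}$. Parseval's identity gives $\sum_j\gamma_j^2\gtrsim t^{m-\frac12}$, while $\gamma_0^2=t^{2m}e^{-2t}$. Choose a large integer $t$, then $N$ large, then $\varepsilon$ small. We obtain a real $y\in W$ such that
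\begin{equation}\label{6Big}
\norm{y}_2=1\qquad\hbox{and}\qquad\Edb\bigl(h_0\,(-tB)^me^{-tB}y\bigr)>\Theta.
\end{equation}

\smallskip
\emph{The maximal function.} Put $n_k=2^kt$ and $U_k=(n_k+1)^mT^{n_k}(T-I)^m$. Then $U_ky^{(l)}=y_{k,l}^{(l)}$ for some $y_{k,l}\in W$, and $y_{k,k}\to(-tB)^me^{-tB}y$ as $k\to\infty$. By (\ref{6Big}), there is $k_0$ such that $|y_{k,k}|\geq\Theta\sqrt M$ on the support $\Delta$ of $h_0$ for all $k>k_0$. Let
$$
x=\sum_{k_0<k\leq k_0+M}y^{(k)},\qquad\hbox{so that}\qquad\norm{x}_p\leq\norm{x}_2=\sqrt M.
$$
For $k_0<k\leq k_0+M$, let $E_k$ be the set where $k$ is the first index greater than $k_0$ with $\omega_k\in\Delta$. These sets are disjoint, and their union has measure $1-(1-\frac1M)^M\geq\frac12$. The reflection $\omega_k\mapsto-\omega_k$ preserves $E_k$. It changes the sign of the term $y_{k,k}^{(k)}$ of $U_kx$ and fixes the other terms. Hence $|U_kx|\geq\Theta\sqrt M$ on at least half of $E_k$, and
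$$
\bignorm{\sup_k|U_kx|}_p\geq 4^{-1/p}\,\Theta\,\norm{x}_p.
$$

\smallskip
\emph{The square function.} Let $m=1$. Let $(s,\widetilde T,\widetilde B,z)$ be either $(p,T,B,y)$ or $(p',T^*,B^*,h_0)$. In both cases $\norm{z}_2=1$, and $t\norm{\widetilde Be^{-t\widetilde B}z}_2>\Theta$ by (\ref{6Big}). The $\ell^2$-valued variables
$$
\xi_k=\bigl((n+1)^{\frac12}\widetilde T^n(\widetilde T-I)z^{(k)}\bigr)_{n\geq 0}
$$
are independent and symmetric. We have $|\xi_k|^2=f_k^{(k)}$, where $f_k$ is a Riemann sum which converges uniformly on $\Omega_0$ to
$$
f=\int_0^\infty u\,\bigl|\widetilde Be^{-u\widetilde B}z\bigr|^2du.
$$
Since $\norm{\widetilde Be^{-u\widetilde B}z}_2$ is nonincreasing in $u$, we have $\Edb f\geq\Theta^2/2$.

Let $x_l=l^{-1/2}\sum_{k\leq l}z^{(k)}$. By Rosenthal's inequality, $\limsup_l\norm{x_l}_s\lesssim 1$. By the Khintchine--Kahane inequality and the law of large numbers, the square function of $x_l$ for $\widetilde T$ has norm
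$$
\frac{1}{\sqrt l}\Bignorm{\sum_{k\leq l}\xi_k}_{L^s(\ell^2)}\gtrsim\Bignorm{\Bigl(\frac1l\sum_{k\leq l}|\xi_k|^2\Bigr)^{\frac12}}_s\ \longrightarrow\ (\Edb f)^{\frac12}\geq\frac{\Theta}{\sqrt2}.
$$
This completes the proof.
\end{proof}

\begin{remark}
The direct sum of the semigroups $(e^{-tA})_{t\geq0}$ above is a bounded analytic semigroup of contractions. The set $\{e^{-tA},\,tAe^{-tA}:t>0\}$ is not $R$-bounded, since otherwise $T=e^{-A}$ would be $R$-analytic. By Weis's theorem \cite{W}, this semigroup and its adjoint fail to have maximal regularity on the half-line. Thus for every $p\neq 2$, contractivity on the positive real axis and bounded analyticity do not imply maximal regularity on $L^p$.
\end{remark}

\end{document}
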